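\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathtools}

\theoremstyle{plain}
\newcounter{documentcounter}
\newtheorem{theorem}[documentcounter]{Theorem}
\newtheorem{proposition}[documentcounter]{Proposition}
\newtheorem{corollary}[documentcounter]{Corollary}
\newtheorem{lemma}[documentcounter]{Lemma}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\theoremstyle{definition}
\newtheorem{definition}[documentcounter]{Definition}
\newtheorem{example}[documentcounter]{Example}
\newtheorem{problem}[documentcounter]{Problem}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\defeq}{\coloneqq}
\newcommand{\set}[2]{\left\{{#1}\,:\,{#2}\right\}}
\newcommand{\card}[1]{\left|#1\right|}
\newcommand{\ZZ}{\mathbb{Z}}
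\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\low}{h^{\mathrm{low}}}

\begin{document}

\title{Stanley's $h$-vector conjecture \\ for large matroids of each rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  In 1977, Stanley conjectured that the $h$-vector of a matroid is a pure $O$-sequence.  This is known in rank at most four and for several special classes.  In this paper, we prove the conjecture for every matroid of rank $r$ without loops or coloops which has at least $2^{Cr^5}$ elements and no series class of more than $r/2+1$ elements.  In particular, it holds for all but finitely many $3$-connected matroids of each rank.  The proof combines a Lefschetz theorem reaching beyond the middle degree with an absorption argument for the ear decomposition of the $h$-vector.

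  We also prove the conjecture, in every rank and size, for matroids in which each series class is at least as large as all later ones together.  Thus every matroid has a series extension satisfying the conjecture.
\end{abstract}

\section{Introduction}

The \emph{$h$-vector} $(h_0, \ldots, h_r)$ of a matroid of rank $r$ counts its bases by their number of internally passive elements, or equivalently by their height in the internal active order.  Stanley \cite{stanley_cm} conjectured that it is always a \emph{pure $O$-sequence}: there should be a set of monomials, closed under division and with all maximal elements of one degree, which has exactly $h_i$ members of degree $i$.  The conjecture has motivated much of the work on matroid activity, and Gillespie \cite[Sec.~5.2]{gillespie} names it as a possible application of his convexity theory for the active orders.

The known cases are of two kinds.  In the first, the matroid has some special structure.  This includes cographic matroids \cite{merino}, cotransversal matroids \cite{oh_cotransversal}, positroids \cite{he_lai_oh}, paving matroids \cite{mnrv}, truncations \cite{ckv}, internally perfect matroids \cite{dall}, and most recently the matroids carrying a \emph{fibre system} in the sense of Oh \cite{oh_relaxed}.  In the second, some parameter is very small: the rank is at most three \cite{hsz,dkk} or four \cite{klee_samper}, the corank is two or there are at most nine elements \cite{dkk}, or the last nonzero entry of the $h$-vector is at most five \cite{ckv}.  A current account appears in \cite{oh_relaxed}.

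In this work, we treat matroids of arbitrary rank whose ground set is large.  Recall that two elements are \emph{in series} if they form a cocircuit.  We call a series class of a rank $r$ matroid \emph{dominant} if it has more than $r/2 + 1$ elements.  Our main result is the following.

\begin{theorem}
  \label{thm:main}
  There is an absolute constant $C$ with the following property.  Let $M$ be a matroid of rank $r$ with no loops, no coloops, and no dominant series class.  If $M$ has at least $2^{Cr^5}$ elements, then its $h$-vector is a pure $O$-sequence.
\end{theorem}

Loops and coloops do not affect the nonzero part of the $h$-vector, so the only structural hypothesis concerns dominant classes.  It is satisfied in each of the following situations.

\begin{corollary}
  \label{cor:main}
  For each $r$, Stanley's conjecture holds for all but finitely many matroids of rank $r$, up to isomorphism, in each of the following classes:
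  \begin{enumerate}
    \item The $3$-connected matroids, and more generally the loopless cosimple matroids.
    \item The matroids without loops or coloops for which $h_{\lceil r/2 \rceil - 1} \neq h_{\lceil r/2 \rceil}$.
    \item The loopless extensions of rank $r$ matroids having no coloops and no dominant series class.
  \end{enumerate}
\end{corollary}

A large matroid need not resemble a uniform one.  For example, if $M_0$ is any matroid, then the $h$-vector of $M_0 \oplus U_{1,n}$ is asymptotically $n$ times a shift of the $h$-vector of $M_0$.  So the sequences in Theorem \ref{thm:main} may decrease through nearly half of their length, and the standard criterion that a \emph{differentiable} sequence is pure \cite[Cor.~3.2]{bmmnz} does not suffice.

We use differentiability only for the initial part of the $h$-vector on which it grows rapidly.  This part can extend past the middle degree, where the $g$-theorem for matroids of Swartz \cite{swartz} and Hausel \cite{hausel} stops, and we need the following Lefschetz theorem.  Here $A(M)$ is the quotient of the Stanley--Reisner ring of $M$ by $r$ generic linear forms.

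\begin{theorem}
  \label{thm:lefschetz}
  Let $M$ be a matroid of rank $r$, and let $2 \leq k \leq r$.  If the ground set of $M$ cannot be covered by $4^r$ flats of rank less than $k$, then multiplication by a generic linear form $A(M)_{j-1} \to A(M)_j$ is injective for every $j \leq k$.
\end{theorem}

For the rest of the $h$-vector, we start from Chari's decomposition \cite{chari} into \emph{ears}, which are the degree enumerators of intervals of monomials.  These intervals can be attached disjointly to a comparatively small order ideal, and this realizes the $h$-vector approximately.  We then show that the error can be removed exactly, by exchanging a small fraction of the ears for pieces of other shapes.  The strategy of keeping a reserve which absorbs any small error is borrowed from extremal combinatorics \cite{rrs}, and the idea of approaching Stanley's conjecture numerically, without a bijection, is due to H\`a, Stokes and Zanello \cite{hsz}.

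Our last result concerns the opposite extreme, where the series classes are as unbalanced as possible.  It requires no assumption on the size of the matroid.

\begin{theorem}
  \label{thm:lacunary}
  Let $M$ be a matroid without coloops whose series classes have sizes $m_1, \ldots, m_k$, where $m_i \geq m_{i+1} + \cdots + m_k$ for every $i$.  Then the $h$-vector of $M$ is a pure $O$-sequence.
\end{theorem}

In particular, every matroid has a series extension which satisfies Stanley's conjecture.  We emphasize that these results do not settle the full conjecture, which remains open even in rank five.

Section \ref{sec:background} collects background on order ideals and matroid $h$-vectors.  Section \ref{sec:head} proves Theorem \ref{thm:lefschetz} and applies it to the initial part of the $h$-vector.  Section \ref{sec:tiles} develops ears and the absorption argument, and Section \ref{sec:construction} constructs the order ideals of Theorems \ref{thm:main} and \ref{thm:lacunary}.  Section \ref{sec:future} describes the cases that are left.

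\section{Background}
\label{sec:background}

We write $[m] \defeq 1 + t + \cdots + t^{m-1}$.  The letter $r$ denotes the rank of the matroid under discussion, and we adopt one nonstandard convention: \emph{the notation $O(x)$ stands for a quantity of absolute value at most $2^{cr^2} x$, where $c$ is an absolute constant.}

\subsection{Order Ideals}

\begin{definition}
  An \defn{order ideal} is a finite nonempty set of monomials closed under division.  It is \defn{pure} if its maximal elements all have the same degree.  The \defn{enumerator} of a finite set $X$ of monomials is $\sum_{u \in X} t^{\deg u}$.  The coefficient sequence of the enumerator of a (pure) order ideal is called a \defn{(pure) $\mathbf{O}$-sequence}.
\end{definition}

We write $X_j$ and $X_{<j}$ for the members of $X$ of degree $j$ and of degree less than $j$.  In the \defn{colex order} on monomials of a fixed degree in $x_1, x_2, \ldots$, a monomial $u$ precedes $u'$ if $u$ has the smaller exponent in the last variable where they differ.  An initial segment of this order is closed under replacing a variable by an earlier one, and for each $v$ the monomials in $x_1, \ldots, x_v$ form an initial segment.

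\begin{proposition}[Macaulay; see \cite{stanley_book}, Sec.~II.2]
  \label{prop:macaulay}
  There are nondecreasing functions $g \mapsto g^{\langle i \rangle}$, satisfying $\binom{v+i-1}{i}^{\langle i \rangle} = \binom{v+i}{i+1}$, such that the following are equivalent for nonnegative integers $g_0 = 1, g_1, \ldots, g_a$:
  \begin{enumerate}
    \item $(g_0, \ldots, g_a)$ is an $O$-sequence.
    \item $(g_0, \ldots, g_a)$ begins the Hilbert function of a standard graded algebra.
    \item $g_{i+1} \leq g_i^{\langle i \rangle}$ for $1 \leq i < a$.
    \item The first $g_j$ monomials of each degree $j \leq a$ in colex order form an order ideal.
  \end{enumerate}
\end{proposition}

\subsection{Matroids}

Our matroid terminology follows \cite{oxley}, and facts about $h$-vectors may be found in \cite{bjorner,stanley_book}.  Let $M$ be a matroid of rank $r$ on the ground set $E$, and let $f_j$ be its number of independent sets of size $j$.  The \defn{$\mathbf{h}$-polynomial} of $M$ is
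\begin{equation}
  \label{eq:f-to-h}
  h_M = \sum_{j=0}^r h_j t^j \defeq \sum_{j=0}^r f_j t^j (1-t)^{r-j},
\end{equation}
and we set $g_j \defeq h_j - h_{j-1}$, with $g_0 = 1$.  The $h_j$ are nonnegative and sum to $f_r$.  Deleting a loop or a coloop does not change $h_M$, and for any other element $e$ we have $h_M = h_{M \setminus e} + t\, h_{M/e}$.

Suppose $M$ has no coloops.  Its \defn{series classes} are the parallel classes of the dual $M^*$, including those of size one.  Any contraction $M/X$ again has no coloops, and its series classes are the nonempty sets $S \setminus X$ with $S$ a series class of $M$.

Let $S$ be a series class of size $m$.  Deleting one element of $S$ turns the others into coloops, and $M \setminus S$ has rank $r - m + 1$ and no coloops.  Either $S$ is independent, or it is a circuit forming a connected component of $M$.  Applying deletion and contraction to the elements of $S$ in turn gives
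\begin{equation}
  \label{eq:series}
  h_M =
  \begin{cases}
    [m]\, h_{M \setminus S} + t^m h_{M/S} & \text{if $S$ is independent,} \\
    [m]\, h_{M \setminus S} & \text{if $S$ is a circuit.}
  \end{cases}
\end{equation}

The \defn{Stanley--Reisner ring} $\RR[M]$ is the quotient of $\RR[x_e : e \in E]$ by the monomials with dependent support.  It is Cohen--Macaulay of dimension $r$, so any linear system of parameters is a regular sequence, and the resulting quotient has Hilbert series $h_M$.

We will also use the following theorem of Huh, Schr\"oter and Wang, which confirmed a conjecture of Mason.

\begin{proposition}[\cite{hsw}]
  \label{prop:mason}
  For any matroid, the sequence $j!\, f_j$ is log-concave.
\end{proposition}

\section{Differentiability Beyond the Middle Degree}
\label{sec:head}

Fix a linear system of parameters $\theta = (\theta_1, \ldots, \theta_r)$ for $\RR[M]$.  If $Y \subseteq E$ is spanning, then $\theta$ is also a system of parameters for the quotient ring $\RR[M|Y]$, and we write $A(M|Y) \defeq \RR[M|Y]/(\theta)$.  We first show that nonzero elements of $A(M)$ can be detected on small restrictions.  The exact sequence used for this also underlies the arguments of \cite{swartz}.

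\begin{lemma}
  \label{lem:detect}
  For each nonzero $u \in A(M)$, there is a spanning set $Z \subseteq E$ with $\card{Z} \leq 2r$ such that the image of $u$ in $A(M|Z)$ is nonzero.
\end{lemma}

\begin{proof}
  We use induction on $r$.  After passing to a spanning restriction, we may assume that $u$ vanishes on every proper spanning restriction.  In particular $M$ has no loops.  If $E$ is a basis, take $Z = E$.  Otherwise, let $e$ be an element which is not a coloop, and consider the exact sequence
  \[
    0 \longrightarrow \RR[M/e][x_e] \xrightarrow{\ \cdot x_e\ } \RR[M] \longrightarrow \RR[M \setminus e] \longrightarrow 0.
  \]
  It remains exact modulo $\theta$, because $\theta$ is a regular sequence on $\RR[M \setminus e]$.  After an invertible linear change of the $\theta_i$, the variable $x_e$ appears in $\theta_r$ and in no other $\theta_i$.  The first term then reduces to $A(M/e) \defeq \RR[M/e]/(\theta_1, \ldots, \theta_{r-1})$, and we obtain
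  \begin{equation}
    \label{eq:exact}
    0 \longrightarrow A(M/e) \xrightarrow{\ \cdot x_e\ } A(M) \longrightarrow A(M \setminus e) \longrightarrow 0.
  \end{equation}
  The same sequence exists for each spanning restriction of $M$ which contains $e$ as a non-coloop, and these sequences commute with the restriction maps.

  Since $u$ vanishes in $A(M \setminus e)$, we have $u = x_e u'$ for a nonzero $u' \in A(M/e)$.  By induction, $u'$ survives on a spanning set $Z'$ of $M/e$ with $\card{Z'} \leq 2r - 2$.  As $e$ is not a coloop, there is an element $e' \neq e$ such that $Z' \cup e'$ spans $M$.  Let $Z = Z' \cup \{e, e'\}$.  Then $u'$ is nonzero in $A((M|Z)/e)$, and $e$ is not a coloop of $M|Z$, so \eqref{eq:exact} for $M|Z$ shows that $u$ is nonzero in $A(M|Z)$.
\end{proof}

\begin{customthm}{\ref{thm:lefschetz}}
  Let $M$ be a matroid of rank $r$, and let $2 \leq k \leq r$.  If the ground set of $M$ cannot be covered by $4^r$ flats of rank less than $k$, then multiplication by a generic linear form $A(M)_{j-1} \to A(M)_j$ is injective for every $j \leq k$.
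\end{customthm}

\begin{proof}
  Let $Z$ be a spanning set with $\card{Z} \leq 2r$.  It has at most $4^r$ subsets, so some element $e = e(Z)$ lies outside the closure of every subset of $Z$ with fewer than $k$ elements.  Thus $e \notin Z$, and no circuit in $Z \cup e$ of size at most $k$ contains $e$.  It follows that $\RR[M|(Z \cup e)]$ agrees with $\RR[M|Z][x_e]$ in degrees at most $k$.

  The latter ring is Cohen--Macaulay of dimension $r + 1$, so generic linear forms $\theta_1, \ldots, \theta_r, \omega$ are a regular sequence on it.  Hence multiplication by $\omega$ is injective on $A(M|(Z \cup e))_{j-1}$ for $j \leq k$.  One generic choice of forms serves for all of the finitely many sets $Z$.

  Now let $u \in A(M)_{j-1}$ be nonzero, and choose $Z$ by Lemma \ref{lem:detect}.  Then $u$ is nonzero in $A(M|(Z \cup e(Z)))$, so $\omega u$ is nonzero there, and therefore also in $A(M)$.
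\end{proof}

When the covering hypothesis fails, a flat of small rank holds a definite fraction of the elements, and this leaves room in Macaulay's inequality.  Combining the two cases gives the statement we need.

\begin{proposition}
  \label{prop:head}
  There is a number $K_0 = O(1)$ with the following property.  Let $M$ be a loopless matroid of rank $r$, let $1 \leq a \leq r$, and suppose that every flat of rank less than $a$ omits at least $K \geq K_0$ elements.  Then for $1 \leq j \leq a$,
  \[
    f_{j-1} = O(f_j/K), \qquad h_j = (1 + O(1/K)) f_j, \qquad g_j = (1 + O(1/K)) f_j,
  \]
  and $(g_0, \ldots, g_a)$ is an $O$-sequence.
\end{proposition}

\begin{proof}
  For $j \leq a$, each independent set of size $j - 1$ has at least $K$ independent extensions by one element, so $j f_j \geq K f_{j-1}$.  The estimates follow from this and \eqref{eq:f-to-h}.  In particular, for $K_0$ large we have $g_j \geq f_j/2$.

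  It remains to prove $g_{i+1} \leq g_i^{\langle i \rangle}$ for $1 \leq i < a$.  If $E$ cannot be covered by $4^r$ flats of rank at most $i$, then by Theorem \ref{thm:lefschetz} the Hilbert function of $A(M)/(\omega)$ begins with $g_0, \ldots, g_{i+1}$, and we are done by Proposition \ref{prop:macaulay}.

  Otherwise, some flat of rank at most $i$ has at least $4^{-r} \card{E}$ elements.  Let $p_j \defeq j!\, f_j / \card{E}^j$, the probability that $j$ elements drawn uniformly with replacement are distinct and independent.  Then $p_{i+1} \leq 1 - 4^{-r(i+1)} \leq 1 - 4^{-r^2}$.  Since $p_1 = 1$, Proposition \ref{prop:mason} gives $p_i \geq p_{i+1}^{(i-1)/i}$, and so
  \[
    p_{i+1} \leq p_{i+1}^{1/i^2}\, p_i^{(i+1)/i} \leq (1 - \delta)\, p_i^{(i+1)/i}, \qquad \text{where } \delta \defeq r^{-2}\, 4^{-r^2}.
  \]
  Setting $x \defeq (i!\, g_i)^{1/i}$, we conclude that
  \[
    (i+1)!\, g_{i+1} \leq (1 - \delta + O(1/K))\, x^{i+1}.
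  \]
  On the other hand, $i!\, f_i \geq K^i$ gives $x \geq K/2$.  The integer $v = \lfloor x \rfloor - i + 1$ satisfies $\binom{v+i-1}{i} \leq x^i/i! = g_i$, so
  \[
    (i+1)!\, g_i^{\langle i \rangle} \geq (i+1)! \binom{v+i}{i+1} \geq (x - i)^{i+1} = (1 + O(1/K))\, x^{i+1}.
  \]
  As $1/\delta = O(1)$, the desired inequality holds for a suitable $K_0 = O(1)$.
\end{proof}

\section{Ears, Tiles, and Absorption}
\label{sec:tiles}

We next study the pieces from which the remainder of the $h$-vector will be assembled.

\begin{definition}
  An \defn{ear} of degree $r$ is a polynomial
  \[
    t^j [e_1 + 1] \cdots [e_k + 1], \qquad j + e_1 + \cdots + e_k = r,
  \]
  where $j, k \geq 0$ and each $e_l \geq 1$.  We call $j$ its \defn{offset} and $e_1, \ldots, e_k$ its \defn{exponents}.
\end{definition}

An ear is the enumerator of the monomials $wu$ with $u$ dividing $y_1^{e_1} \cdots y_k^{e_k}$, for a fixed monomial $w$ of degree $j$.  Its coefficients are positive in degrees $j, \ldots, r$, equal to $1$ in degrees $j$ and $r$, and have sum at most $2^r$.  A product of ears is an ear.  The first part of the next proposition is due to Chari \cite{chari}.  The other two parts control which ears occur.

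\begin{proposition}
  \label{prop:ears}
  Let $M$ be a matroid of rank $r$ without coloops.
  \begin{enumerate}
    \item \label{p:sum} Repeated use of \eqref{eq:series} expresses $h_M$ as a sum of ears of degree $r$.
    \item \label{p:short} If $0 \leq \kappa \leq r$ and every series class of $M$ has at most $\kappa + 1$ elements, then any such expression contains an ear with offset at most $r - \kappa$ and all exponents at most $\kappa$.
    \item \label{p:flat} If $F \subseteq E$ and $M|F$ has no coloops, then $h_M - h_{M|F}\, h_{M/F}$ is a possibly empty sum of ears of degree $r$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  We use induction on $\card{E}$.  The empty matroid has $h$-polynomial $1$, and Part \ref{p:sum} follows at once.

  For Part \ref{p:short}, let $S$ be the first series class used, and let $m = \card{S}$.  If $r - m + 1 \leq \kappa$, take the ear of offset $0$ in $h_{M \setminus S}$ and multiply it by $[m]$.  Otherwise $\kappa \leq r - m$, and the inductive hypothesis applies to $M/S$ with the same $\kappa$.  If $S$ is independent, multiply the resulting ear by $t^m$.  If $S$ is a circuit, then $M/S = M \setminus S$, and we multiply it by $[m]$.

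  Part \ref{p:flat} is trivial if $F = E$.  Otherwise let $S$ be a series class of size $m$ which is not contained in $F$.  Since $F$ is a union of circuits, $S$ is disjoint from $F$, and so it is also a series class of $M/F$.  Let $D(M) \defeq h_M - h_{M|F}\, h_{M/F}$, and apply \eqref{eq:series} to both $M$ and $M/F$.  This gives
  \[
    D(M) = [m]\, D(M \setminus S) +
    \begin{cases}
      0 & \text{if $S$ is a circuit of $M$,} \\
      t^m h_{M/S} & \text{if $S$ is a circuit of $M/F$ but not of $M$,} \\
      t^m D(M/S) & \text{if $S$ is independent in $M/F$,}
    \end{cases}
  \]
  where in the last case we use $(M/S)|F = M|F$.  The claim follows by induction.
\end{proof}

For the rest of this section, fix $r \geq 2$, and let all ears have degree $r$.  We enlarge the supply of pieces as follows.

\begin{definition}
  For $1 \leq j \leq r$, a \defn{tile} of \defn{level} $j$ is a polynomial of one of three kinds:
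  \begin{itemize}
    \item An ear of offset $j$.
    \item A polynomial $t^j ([e+1] + [e]) R$, where $t^j [e+1] R$ is an ear of offset $j$ and $e$ is one of its exponents.
    \item The polynomial $T_j \defeq \sum_{i=j}^r \binom{r}{i} t^i$.
  \end{itemize}
  We write $\TT_a$ for the set of finite, possibly empty, sums of tiles of level at least $a$.
\end{definition}

Every tile is monic of degree $r$.  There are at most $2^r$ ears, and hence at most $8^r$ tiles.  The useful feature of tiles is that many disjoint copies of one can be attached to a small order ideal.  The construction is a variant of the classical linear construction of orthogonal arrays \cite{bush}.

\begin{lemma}
  \label{lem:packing}
  Let $T$ be a tile of level $j$, and let $q > r$ be prime.  Among the monomials of degree at most $r$ in $rq$ variables, there are pairwise disjoint sets $\Sigma$ and $X_\alpha$, for $\alpha \in \FF_q^j$, such that:
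  \begin{enumerate}
    \item $\Sigma$ is an order ideal with $\card{\Sigma} \leq 2^r q^{j-1}$, and each $\Sigma \cup X_\alpha$ is an order ideal.
    \item Each $X_\alpha$ has enumerator $T$, and all of its members divide its member of degree $r$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We first find positive integers $d_1, \ldots, d_k$ with sum $r$, and vectors $v_1, \ldots, v_k$ spanning $\FF_q^j$, such that
  \begin{equation}
    \label{eq:spanning}
    T = \sum_{U} \prod_{l \in U} t\, [d_l],
  \end{equation}
  where $U$ runs over the sets of indices whose vectors span $\FF_q^j$.

  For an ear, let $d_1 = \cdots = d_j = 1$ and let $v_1, \ldots, v_j$ be a basis.  Let the remaining $d_l$ be the exponents of the ear, with $v_l = 0$.  For a tile of the second kind, do the same for the underlying ear, except that the index of the exponent $e$ receives the vector $v_j$.  The sum in \eqref{eq:spanning} is then $t^{j-1}((1+t)[e+1] - 1) R = T$.  For $T_j$, let $k = r$, $d_l = 1$, and $v_l = (1, l, \ldots, l^{j-1})$, so that any $j$ of the vectors form a basis.

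  Now take variables $x_{l,c}$ for $1 \leq l \leq k$ and $c \in \FF_q$, and let
  \[
    \mu_\alpha \defeq \prod_{l=1}^k x_{l,\, \alpha \cdot v_l}^{d_l}, \qquad \alpha \in \FF_q^j.
  \]
  Call a monomial \emph{spanning} if the vectors $v_l$ belonging to its variables span $\FF_q^j$.  Let $X_\alpha$ be the set of spanning divisors of $\mu_\alpha$, and let $\Sigma$ be the set of non-spanning divisors of all the $\mu_\alpha$.  A spanning divisor determines $\alpha$, so these sets are disjoint, and $X_\alpha$ has enumerator $T$ by \eqref{eq:spanning}.

  A member of $\Sigma$ is determined by its list of exponents, for which there are at most $\prod_l (d_l + 1) \leq 2^r$ choices, together with the restriction of the functional $\alpha$ to the corresponding proper subspace.  This bounds $\card{\Sigma}$, and the remaining assertions are immediate.
\end{proof}

The following proposition is the heart of the argument.  It says that a modest reserve of suitable ears can compensate for an arbitrary error.

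\begin{proposition}
  \label{prop:absorb}
  Let $1 \leq a \leq r$ and $\sigma \defeq \lceil r/2 \rceil$.  For each $i$ with $a \leq i \leq \max(a, \sigma)$, let $P_i$ be an ear whose offset lies between $a$ and $i$ and whose exponents are at most $r - i$.  Let $P \defeq \sum_i P_i$.

  If $G$ is an integer polynomial supported in degrees $a, \ldots, r$ with coefficients of absolute value at most $L$, then $cP - G \in \TT_a$ for some nonnegative integer $c = O(L)$.
\end{proposition}

\begin{proof}
  Say that a polynomial $G$ has \emph{cost} $c \geq 0$ if $cP - G \in \TT_a$.  Then it also has any larger integer cost, and costs add under addition of polynomials.  If $G$ has cost $c$ and $G - G' \in \TT_a$, then $G'$ has cost $c$.  Each $P_i$ has cost $1$.

  For $a \leq k \leq r$, let $\tau_k \defeq t^k + \cdots + t^r$.  This is an ear, so $-\tau_k$ has cost $0$.  Expanding in the $\tau_k$ shows the following, for $\ell \geq a$ and any nonnegative integer $L$.
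  \begin{itemize}
    \item[($*$)] If $\tau_\ell, \ldots, \tau_r$ have cost $c$, then every integer polynomial supported in degrees $\ell, \ldots, r$ with coefficients of absolute value at most $L$ has cost $2rLc$.
  \end{itemize}
  It therefore suffices to show that $\tau_a, \ldots, \tau_r$ have cost $O(1)$.  We use two exchanges.

  \medskip\noindent
  \emph{First exchange: if an ear $t^j [e+1] R$ of offset $j \geq a$ has cost $c$, then the ear $t^{j+e} R$ has cost $2c$.}  This follows from the identity
  \[
    2\, t^j [e+1] R = t^{j+e} R + t^j ([e+1] + [e]) R.
  \]

  \noindent
  \emph{Second exchange: if an ear $Q$ of offset $j \geq \max(a, r/2)$ has cost $c$, then $\tau_j, \ldots, \tau_r$ have cost $(r!)^2 c$.}  Any integer polynomial $\sum_{i=j}^r q_i t^i$ equals $\sum_{i=j}^r \lambda_i T_i$, where
  \[
    \lambda_i = q_i \Big/ \binom{r}{i} - q_{i-1} \Big/ \binom{r}{i-1} \in \frac{1}{r!}\, \ZZ, \qquad q_{j-1} = 0.
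  \]
  For $\tau_k$, all of these coordinates are at most $1$.  We claim that for $Q$ they are all positive.

  Let $e_1, e_2, \ldots$ be the exponents of $Q$, and let $b_d$ be the number of integer vectors $u$ with $0 \leq u_l \leq e_l$ and coordinate sum $\card{u} = d$.  Summing over such vectors,
  \[
    d\, b_d = \sum_{\card{u} = d}\ \sum_l u_l = \sum_{\card{u} = d-1}\ \sum_{l \,:\, u_l < e_l} (u_l + 1) \leq (r - j)\, b_{d-1}.
  \]
  The coefficients of $Q$ are $q_i = b_{i-j} = b_{r-i}$.  Since $r - j \leq j$, we obtain for $j \leq i < r$ that
  \[
    (r - i)\, q_i \leq (r - j)\, q_{i+1} < (i + 1)\, q_{i+1},
  \]
  which says $\lambda_{i+1} > 0$.  Clearly $\lambda_j > 0$ as well, proving the claim.

  Hence for $k \geq j$, the polynomial $r!\, (r!\, Q - \tau_k)$ is a nonnegative integer combination of $T_j, \ldots, T_r$.  Adding $(r! - 1) \tau_k$ gives $(r!)^2 Q - \tau_k \in \TT_a$, as required.

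  \medskip
  If $a \geq r/2$, the second exchange applied to $P_a$ finishes the proof.  So suppose $a < r/2$, and let $a \leq i \leq \sigma$, noting that $\sigma < r$.  Use the first exchange to move the exponents of $P_i$ into its offset one at a time, until the offset first exceeds $i$.  The last two ears in this process have the form
  \[
    Q = t^j [e+1] R, \qquad Q' = t^{j+e} R, \qquad a \leq j \leq i < j + e,
  \]
  and both have cost $2^r$.  Write $R = \sum_k R_k t^k$.  Because $e \leq r - i$, the degree $r - j - e$ of $R$ is at least $i - j$, and so $R_{i-j} \geq 1$.

  Let $i < \ell \leq j + e$.  Since $[e+1] \equiv (1-t)^{-1}$ modulo $t^{e+1}$, the polynomial
  \[
    \sum_{k=j}^{\ell - 1} R_{k-j}\, \tau_k - Q
  \]
  is supported in degrees $\ell, \ldots, r$, and its coefficients have absolute value at most $2^r$.  The sum contains $\tau_i$ at least once, so ($*$) gives the following.
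  \begin{itemize}
    \item[($**$)] If $\tau_\ell, \ldots, \tau_r$ have cost $c$, then $\tau_i$ has cost $2^r (1 + 2rc)$.
  \end{itemize}

  Take first $i = \sigma$ and $\ell = j + e$.  The second exchange applied to $Q'$ bounds the costs of $\tau_\ell, \ldots, \tau_r$, so ($**$) bounds the cost of $\tau_\sigma$.  Applying the second exchange to the ear $\tau_\sigma$ now shows that all of $\tau_\sigma, \ldots, \tau_r$ have cost $O(1)$.  Finally, apply ($**$) with $\ell = i + 1$ for $i = \sigma - 1, \ldots, a$ in turn.  Each of these at most $r$ steps multiplies the bound by at most $3r\, 2^r$, so the final cost is $O(1)$.
\end{proof}

\begin{example}
  Let $r = 3$ and $a = 1$, and record polynomials by their coefficients in degrees $1, 2, 3$.  The ears of positive offset are $Q = t(1+t)^2 = (1,2,1)$ and $\tau_1, \tau_2, \tau_3$.  No polynomial $cQ - \tau_1$ is a sum of these, since its second coefficient is more than twice its third.  With tiles, however,
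  \[
    7\,(1,2,1) - (1,1,1) = 3\,(2,3,1) + (0,3,1) + (0,1,1) + (0,0,1),
  \]
  where $(2,3,1) = t([2] + [1])[2]$ and $(0,3,1) = T_2$.
\end{example}

\section{Constructing the Order Ideals}
\label{sec:construction}

We can now assemble the preceding results to prove the main theorem.

\begin{customthm}{\ref{thm:main}}
  There is an absolute constant $C$ with the following property.  Let $M$ be a matroid of rank $r$ with no loops, no coloops, and no dominant series class.  If $M$ has at least $2^{Cr^5}$ elements, then its $h$-vector is a pure $O$-sequence.
\end{customthm}

\begin{proof}
  The case $r \leq 1$ is trivial, so let $r \geq 2$.  Let $K = 2^{C_1 r^2}$ for a sufficiently large absolute integer $C_1$, and suppose that $\card{E} \geq K^{2r^3}$.  This corresponds to $C = 2C_1$.  None of the implied constants below depends on $C_1$.

  \medskip\noindent
  \emph{Step 1: the end of rapid growth.}  Let $c_j$ be the least number of elements omitted by a flat of rank $j$, so that $\card{E} = c_0 > c_1 > \cdots > c_r = 0$.  Let $a$ be the least index with $c_a < K^{r-a}$.  Then $a \geq 1$, and
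  \begin{equation}
    \label{eq:gap}
    c_{a-1} \geq K^{r-a+1} \geq K(c_a + 1).
  \end{equation}
  Let $N \defeq f_a$.  Proposition \ref{prop:head} applies, and shows that $(g_0, \ldots, g_a)$ is an $O$-sequence, that $g_a \geq N/2$, that $f_j$, $h_j$ and $g_j$ are $O(N/K)$ for $j < a$, and that $N \geq f_1 \geq K^{2r^3}$.

  Fix a flat $F$ of rank $a$ which omits exactly $c_a$ elements.  A basis of $M$ consists of an independent subset of $F$ and at most $r$ other elements, so
  \begin{equation}
    \label{eq:top}
    h_r \leq f_r \leq (c_a + 1)^r (f_0 + \cdots + f_a) \leq 2 K^{r^2} N \leq N^{1 + 1/r}.
  \end{equation}

  \noindent
  \emph{Step 2: a reserve of ears.}  The restriction $M|F$ has no coloop, since removing one would give a flat of rank $a - 1$ omitting only $c_a + 1$ elements.  The number of independent $a$-sets not contained in $F$ is at most $c_a f_{a-1}$.  This is at most $aN/K$, by \eqref{eq:gap} and the inequality $a f_a \geq c_{a-1} f_{a-1}$.  So by \eqref{eq:f-to-h}, the leading coefficient of $h_{M|F}$ is $N + O(N/K)$, and its other coefficients are $O(N/K)$.

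  Write $h_{M|F}$ as a sum of ears of degree $a$.  The number of ears is the leading coefficient, and each ear of offset $j < a$ contributes $1$ to the coefficient of $t^j$.  Hence at least $N/2$ of the ears are equal to $t^a$.

  Now let $a \leq i \leq \max(a, \lceil r/2 \rceil)$.  Every series class of $M/F$ has at most $r - i + 1$ elements.  For $i = a$ this holds because $M/F$ has rank $r - a$, and for $i \leq \lceil r/2 \rceil$ it holds because $M$ has no dominant class.  By Proposition \ref{prop:ears}, Part \ref{p:short}, a fixed ear decomposition of $h_{M/F}$ contains an ear with offset at most $i - a$ and exponents at most $r - i$.  Let $P_i$ be $t^a$ times this ear, and let $P \defeq \sum_i P_i$.

  The $P_i$ satisfy the hypotheses of Proposition \ref{prop:absorb}.  By Proposition \ref{prop:ears}, Part \ref{p:flat}, we may fix an expression of $h_M$ as a sum of ears in which each $P_i$ occurs at least $N/2$ times.  Let $\low$ be the sum of the ears of offset less than $a$ in this expression.  There are at most $h_0 + \cdots + h_{a-1}$ of these, so the coefficients of $\low$ are $O(N/K)$.  Also, $\low$ agrees with $h_M$ in degrees less than $a$.

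  \medskip\noindent
  \emph{Step 3: room for the tiles.}  Let $\Gamma$ be the colex order ideal with enumerator $\sum_{j \leq a} g_j t^j$.  Since $g_a \geq N/2$, it contains every monomial of degree at most $a$ in the first $v \defeq \lfloor N^{1/a}/2 \rfloor$ variables.  Rename the first $r$ variables $y_1, \ldots, y_r$, and let $W$ be the set of monomials in $\Gamma_a$ which involve none of these.

  By Bertrand's postulate, choose primes $q_a, \ldots, q_r$ with $\xi_j < q_j \leq 2\xi_j$, where
  \[
    \xi_a \defeq 64^{-r} N^{1/a}, \qquad \xi_j \defeq N^{(1 + 1/r)/j} \quad \text{for } j > a.
  \]
  All of these primes exceed $r$.  We have $q_a^{a-1} \leq N^{1 - 1/a} \leq N/K$, and for $j > a$,
  \[
    q_j^a \leq q_j^{j-1} \leq 2^r N^{1 - 1/r^2} \leq N/K \leq q_a^a.
  \]
  In particular $q_j \leq q_a$, and $q_j^{j-1} \leq N/K$ for every $j \geq a$.

  For each tile $T$ of level $j \geq a$, apply Lemma \ref{lem:packing} with $q = q_j$, obtaining an order ideal $\Sigma^T$ and sets $X^T_\alpha$.  Since $r + 8^r r q_a \leq v$, we can do this using pairwise disjoint sets of variables, taken from the first $v$ variables and avoiding $y_1, \ldots, y_r$.

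  \medskip\noindent
  \emph{Step 4: the base.}  Let $\Lambda$ be the union of the following order ideals:
  \begin{itemize}
    \item The set $\Gamma \setminus W$.
    \item The set of monomials $w'u$ of degree at most $r$, where $w'$ is a proper divisor of a member of $W$ and $u$ is a monomial in $y_1, \ldots, y_r$.
    \item The sets $\Sigma^T$.
  \end{itemize}
  We have $\Lambda_{<a} = \Gamma_{<a}$.  Indeed, if $w'$ divides $w \in W$ and $\deg(w'u) < a$, then $w'u$ divides a monomial obtained from $w$ by replacing some variables with earlier ones, so it lies in $\Gamma$.  The members of $\Sigma^T$ of degree less than $a$ lie in $\Gamma$ by the choice of $v$.  Moreover,
  \[
    \card{\Lambda} \leq (1 + r + 4^r) \card{\Gamma_{<a}} + 16^r N/K = O(N/K).
  \]

  Let $z$ be a new variable, and let
  \[
    B \defeq \set{u z^k}{u \in \Lambda,\ 0 \leq k \leq r - \deg u}.
  \]
  This is a pure order ideal with maximal elements of degree $r$.  Its enumerator $b$ has coefficients at most $\card{\Lambda}$, and its coefficient in degree $j < a$ is $g_0 + \cdots + g_j = h_j$.

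  \medskip\noindent
  \emph{Step 5: absorbing the error.}  The polynomial $b - \low$ is supported in degrees $a, \ldots, r$, and its coefficients are $O(N/K)$.  By Proposition \ref{prop:absorb}, there is $c = O(N/K)$ such that $cP - (b - \low)$ is a sum of tiles of level at least $a$.  Since tiles are monic of degree $r$, this sum has $O(N/K)$ terms.

  For $C_1$ large we have $rc \leq N/2$, so by Step 2 the polynomial $h_M - \low - cP$ is a sum of ears of offset at least $a$.  Thus
  \begin{equation}
    \label{eq:final}
    h_M - b = \bigl(h_M - \low - cP\bigr) + \bigl(cP - (b - \low)\bigr)
  \end{equation}
  is a sum of tiles of level at least $a$.  There are at most $h_r$ terms in all, and only $O(N/K)$ of them are not ears.

  \medskip\noindent
  \emph{Step 6: placing the tiles.}  A tile of level $j > a$ occurs in \eqref{eq:final} at most $N^{1+1/r} < q_j^j$ times, by \eqref{eq:top}.  A tile of level $a$ which is not an ear occurs $O(N/K)$ times, and for $C_1$ large this is less than $64^{-r^2} N < q_a^a$.  So to each term $T$ of \eqref{eq:final}, other than the ears of offset $a$, we can assign its own set $X^T_\alpha$.  Let $\OO'$ be the union of $B$ with the assigned sets.

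  A monomial in $X^T_\alpha$ has degree at least $a$, involves only the variables reserved for $T$, and does not lie in $\Sigma^T$.  So it does not lie in $B$, and the union is disjoint.  By Lemma \ref{lem:packing}, $\OO'$ is a pure order ideal, and $h_M$ exceeds its enumerator by exactly the ears of offset $a$ in \eqref{eq:final}.

  The number of these remaining ears is $h_a - \card{\OO'_a}$.  Now $\OO'_a$ contains $h_{a-1}$ multiples of $z$, as well as all of $\Gamma_a \setminus W$.  Hence
  \[
    h_a - \card{\OO'_a} \leq g_a - \card{\Gamma_a \setminus W} - \card{W \cap \OO'} = \card{W \setminus \OO'},
  \]
  and we may assign to each remaining ear $t^a [e_1 + 1] \cdots [e_k + 1]$ its own monomial $w \in W \setminus \OO'$.  Let $\OO$ be obtained from $\OO'$ by adding, for each of these ears, the set
  \[
    \set{wu}{u \text{ divides } y_1^{e_1} \cdots y_k^{e_k}}.
  \]
  These sets are disjoint from each other because the monomials $w$ are distinct and free of $y_1, \ldots, y_r$.  They are disjoint from $\OO'$ because $\OO'$ is an order ideal not containing $w$.  A divisor of $wu$ either lies in the same set, or has the form $w'u'$ with $w'$ a proper divisor of $w$, and then it lies in $\Lambda$.  Finally, each added monomial divides an added monomial of degree $r$.  We conclude that $\OO$ is a pure order ideal with enumerator $h_M$.
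\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
  It suffices to check that the matroids in question, apart from finitely many, have no loops, coloops, or dominant series class.  A cosimple matroid has no coloops and only trivial series classes, and a $3$-connected matroid with at least four elements is simple and cosimple.  This gives the first part.

  For the second part, suppose $S$ is a dominant class of size $m$, and let $\sigma = \lceil r/2 \rceil$.  Then $r - m + 1 < \sigma < m$.  By \eqref{eq:series}, the polynomial $(1 - t) h_M$ agrees modulo $t^m$ with $h_{M \setminus S}$, which has degree $r - m + 1$.  Hence $h_{\sigma - 1} = h_\sigma$.

  For the last part, let $M_0$ be a spanning restriction of $M$ without coloops.  Every cocircuit of $M$ contains a cocircuit of $M_0$.  So $M$ has no coloops, and each of its nontrivial series classes lies within a series class of $M_0$.
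\end{proof}

We finish with Theorem \ref{thm:lacunary}.  Constantinescu, Kahle and Varbaro \cite{ckv} observed that order ideals for the two terms of \eqref{eq:series} can be stacked, provided that one of them projects into the other.  We show that under our hypothesis this condition holds throughout the recursion, by proving it for all \emph{quotients} at once.  Recall that a matroid $L'$ is a quotient of a matroid $L$ on the same ground set if every flat of $L'$ is a flat of $L$.  This relation is preserved by contraction, a quotient of equal rank is $L$ itself, and $L/X$ is always a quotient of $L \setminus X$ \cite[Sec.~7.3]{oxley}.

\begin{customthm}{\ref{thm:lacunary}}
  Let $M$ be a matroid without coloops whose series classes have sizes $m_1, \ldots, m_k$, where $m_i \geq m_{i+1} + \cdots + m_k$ for every $i$.  Then the $h$-vector of $M$ is a pure $O$-sequence.
\end{customthm}

\begin{proof}
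  We work with dual matroids, and identify monomials with their exponent vectors.  Give each $i \in \{1, \ldots, k\}$ the weight $m_i$.  For a matroid $L$ of rank $d$ on a subset of $\{1, \ldots, k\}$, let $w(L)$ be the total weight of its non-loops, and define $\OO(L) \subseteq \ZZ_{\geq 0}^d$ as follows.

  If $d = 0$, then $\OO(L)$ is a single point.  Otherwise let $p$ be the smallest non-loop of $L$, let $S$ be its parallel class, and let $m$ be the weight of $S$.  Set
  \[
    \OO(L) \defeq \bigl(\{0, \ldots, m-1\} \times \OO(L/p)\bigr) \ \cup\ \bigl((m, 0, \ldots, 0) + \OO(L \setminus S)\bigr),
  \]
  omitting the second set if $L \setminus S$ has rank less than $d$.  Loops play no role in this definition, so $\OO(L/p) = \OO(L/S)$.  The enumerators satisfy the dual form of \eqref{eq:series}.  Hence if $L$ is the simplification of $M^*$, with $i$ representing the class of size $m_i$, then $\OO(L)$ has enumerator $h_M$.

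  Let $\pi$ denote deletion of the first coordinate.  We prove the following for $d \geq 1$, by induction on the number of elements of $L$.
  \begin{enumerate}
    \item[(a)] $\OO(L)$ is a pure order ideal with top degree $w(L) - d$, and $\pi(\OO(L)) = \OO(L/p)$.
    \item[(b)] If $L'$ is a quotient of $L$ of rank $d - 1$, then $\pi(\OO(L)) \subseteq \OO(L')$.
  \end{enumerate}

  For (a), if $L \setminus S$ has rank $d$, then $L/S$ is a quotient of it of rank $d - 1$, so $\pi(\OO(L \setminus S)) \subseteq \OO(L/p)$ by induction.  Whether or not the second set is present, it follows that $\OO(L)$ is an order ideal with projection $\OO(L/p)$.  Since $w(L/p) = w(L \setminus S) = w(L) - m$, the maximal elements of both sets have degree $w(L) - d$.

  For (b), suppose first that $p$ is a loop of $L'$.  Then $L'/p$ is a quotient of $L/p$ of the same rank, so $\OO(L') = \OO(L'/p) = \OO(L/p)$.  Otherwise $d \geq 2$, and $p$ is the smallest non-loop of $L'$.  Applying (b) to $L/p$ and its quotient $L'/p$ gives $\pi(\OO(L/p)) \subseteq \OO(L'/p)$.  By the hypothesis on the weights, every member of $\OO(L/p)$ has degree at most $w(L/p) - 1 \leq m_p - 1$.  Therefore
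  \[
    \pi(\OO(L)) = \OO(L/p) \subseteq \{0, \ldots, m_p - 1\} \times \OO(L'/p) \subseteq \OO(L'). \qedhere
  \]
\end{proof}

\section{Future Work}
\label{sec:future}

By Theorem \ref{thm:main}, a counterexample to Stanley's conjecture without loops or coloops must either have a dominant series class or have size bounded in terms of its rank.  Each alternative suggests a problem.

\subsection{Dominant Series Classes}

Hibi \cite{hibi} showed that every pure $O$-sequence $(h_0, \ldots, h_r)$ with $h_r \neq 0$ satisfies $h_{\lceil r/2 \rceil - 1} \leq h_{\lceil r/2 \rceil}$.  A dominant class forces equality here, so an arbitrary error can no longer be absorbed, and the base $B$ would have to be chosen with more care.  Theorem \ref{thm:lacunary} handles an extreme case by an exact construction, and it may be possible to combine the two methods.

\begin{problem}
  Remove the hypothesis on dominant series classes from Theorem \ref{thm:main}.
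\end{problem}

\subsection{Smaller Ground Sets}

We have not tried to optimize the bound $2^{Cr^5}$.  A bound polynomial in $r$ would seem to need a new idea, since a single ear can already have coefficients exponential in $r$.

\begin{problem}
  Determine whether Theorem \ref{thm:main} holds with a threshold polynomial in $r$.
\end{problem}

One may also fix the corank instead of the rank.  The order ideal then lives in a fixed number of variables, so the packings of Lemma \ref{lem:packing} are unavailable.

\begin{problem}
  Determine whether Stanley's conjecture holds for all but finitely many $3$-connected matroids of each corank.
\end{problem}

\end{document}
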